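\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lss}{\lesssim_*}
\newcommand{\jk}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}

\begin{document}

\title{Strong convergence of the Verlet circuit for the $\phi^4$ quantum field in $2+1$ dimensions below a sharp Courant threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
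\maketitle

\begin{abstract}
The Verlet discretization of the quantum $\phi^4$ field on the two-dimensional torus is a quantum cellular automaton. We study its continuum limit when the ratio $\kappa$ of time step to mesh size is fixed. For $\kappa<1/2$ and every positive coupling we prove that, with an explicit mass renormalization, the circuit converges strongly to the dynamics of the renormalized $\phi^4_3$ Hamiltonian. The threshold is sharp. For $1/2<\kappa<1/\sqrt2$ the linear scheme is still stable, but every state with few particles heats up in a time that tends to zero with the mesh size.
\end{abstract}

\noindent\textbf{Key words.} quantum cellular automaton, $\phi^4_3$ model, Verlet method, CFL condition, strong convergence, Floquet heating

\noindent\textbf{AMS subject classifications.} 81T08, 81T25, 81T27, 65M12, 65P10

\section{Introduction}
We study the quantum field associated with the semi-linear wave equation
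\[
\partial_t^2\phi=\Delta\phi-m^2\phi-4\lambda\phi^3\qquad\text{in }\T\times\mathbb R,
\]
where $\T=(\mathbb R/\mathbb Z)^2$, $m>0$ and $\lambda>0$. On a grid of mesh size $h$, with $1/h$ an odd integer, the field and its momentum satisfy $[\phi_x,\pi_{x'}]=ih^{-2}\delta_{xx'}$. One step of the Verlet method, of length $\tau=\kappa h$, is the unitary operator
\begin{equation}\label{circuit}
\begin{gathered}
U_h=e^{-i\tau\mathcal V/2}e^{-i\tau\mathcal K}e^{-i\tau\mathcal V/2},\\
\mathcal K=\frac{h^2}{2}\sum_x\pi_x^2,\qquad
\mathcal V=h^2\sum_x\Big(\tfrac12|\nabla_h\phi_x|^2+\tfrac12m_h^2\phi_x^2+\lambda\phi_x^4\Big),
\end{gathered}
\end{equation}
where $\nabla_h$ is the forward difference and $m_h$ is the bare mass. Each factor is a product of commuting local gates. Hence $U_h$ is a quantum cellular automaton, with an exact light cone. The question is whether it has the correct continuum limit when the Courant number $\kappa$ is fixed. The light cone forces $\tau=O(h)$, so this is the largest admissible order of the time step. Standard Trotter estimates do not apply, because at the grid scale the splitting error of one step does not tend to zero.

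We first recall the work on this question. The algorithm of Jordan, Lee and Preskill \cite{JLP} approximates the continuous-time lattice theory and estimates the lattice error by effective field theory. Rigorous simulation bounds for the lattice model itself are given in \cite{LS}. Farrelly and Streich \cite{FS} proposed to use \eqref{circuit} with $\tau$ proportional to $h$. They identified it with the real-time lattice path integral, and inferred its continuum limit from experience with lattice field theory. A fixed ratio $\tau/h$ is also advocated in \cite{CLLL}, through analytic continuation from Euclidean lattices. Neither paper proves convergence. Earlier interacting automata concern one space dimension \cite{DdV,ABF}; see the review \cite{Far}.

Secondly, a circuit conserves energy only modulo $2\pi/\tau$, and so it can heat. For bounded local interactions heating is exponentially slow in $1/\tau$ \cite{ADHH}, but here the local energy scale is itself of order $1/\tau$. Thresholds in the step size have been observed numerically for spin chains \cite{HHZ,ISP}, and \cite{ISP} relates them to the bandwidth of a few quasi-particles. A vacuum instability of the discrete-time Dirac field is analyzed in \cite{GS,Bee}.

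Concerning the limit, Glimm \cite{Gl} constructed the $\phi^4_3$ Hamiltonian by a dressing transformation, and Glimm and Jaffe \cite{GJ} proved that it is bounded below. Barashkov and Gunaratnam \cite{BGu} constructed a Hamiltonian on the torus from the Euclidean measure.

Our aim is to answer the question on $\T$, without a smallness condition on $\lambda$. The linear scheme is stable for $\kappa<1/\sqrt2$. We show that the interacting circuit converges for $\kappa<1/2$, to a limit that does not depend on $\kappa$ (Theorem \ref{thm:main}). For $1/2<\kappa<1/\sqrt2$ it does not converge in this sense (Theorem \ref{thm:heat}). The value $1/2$ is where four quasi-particles at the corner of the Brillouin zone reach the total energy $2\pi/\tau$. As far as we know, this is the first proof of an interacting continuum limit for a quantum cellular automaton in more than one space dimension. The limit is the one defined by the usual renormalized Hamiltonians with a momentum cutoff, whose convergence we prove along the way. We do not compare it with the operator of \cite{BGu}, and we do not treat $\kappa=1/2$ or infinite volume.

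Section \ref{sec:prelim} introduces the cutoff Hamiltonians and the Fock representation of the circuit. In Section \ref{sec:apriori} we bound the number of particles at low energy. Section \ref{sec:dress} constructs a dressing transformation that removes the highest frequencies. Convergence is proved in Section \ref{sec:conv} and heating in Section \ref{sec:heat}.

\section{Preliminaries and notation}\label{sec:prelim}
Momenta $k$ range over $2\pi\mathbb Z^2$. We write $\jk k=(1+|k|^2)^{1/2}$ and $\omega(k)=(m^2+|k|^2)^{1/2}$. Let $\F$ be the bosonic Fock space over $\ell^2(2\pi\mathbb Z^2)$, with vacuum $\Omega$, annihilation operators $a_k$ and number operator $N$. Let $\mathcal D$ be the span of the vectors $a_{k_1}^*\cdots a_{k_j}^*\Omega$. The Weyl operators are $\WW(f)=\exp(i(a^*(f)+a(f)))$, where $f$ has finite support.

A regularization consists of a finite symmetric set $\B$ of momenta and two even positive functions $\eps,\nu$. We put $g=1_\B/(2\nu)$ and
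\begin{equation}\label{fields}
\begin{gathered}
\phi_k^+=g(k)^{1/2}a_k^*,\qquad \phi_k^-=g(k)^{1/2}a_{-k},\qquad \phi(x)=\sum_ke^{-ikx}(\phi_k^++\phi_k^-),\\
H_0=\sum_k\eps(k)a_k^*a_k,\qquad V=\lambda\int\wick{\phi^4}+\sigma\int\wick{\phi^2}.
\end{gathered}
\end{equation}
The letter $E$ in a sum over momenta denotes the sum of their energies $\eps$. For the cutoff Hamiltonians the mass counterterm is
\begin{equation}\label{sigma}
\sigma=96\lambda^2\sum_{q_1+q_2+q_3=0}\frac{g(q_1)g(q_2)g(q_3)}{E}.
\end{equation}
For $\B=\{|k|\le\Lambda\}$ and $\eps=\nu=\omega$ we write $H_\Lambda=H_0+V_\Lambda$. This is an anharmonic oscillator with finitely many degrees of freedom, plus free modes. It is self-adjoint with compact resolvent, and we denote its lowest eigenvalue by $E_\Lambda$.

For the circuit let $\B_h=\{|k|_\infty<\pi/h\}$ and $\omega_h(k)^2=m^2+4h^{-2}\sum_i\sin^2(hk_i/2)$. We assume throughout the CFL condition $\kappa<1/\sqrt2$ and that $h$ is small. On $\B_h$ define
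\begin{equation}\label{latt}
\eps=\frac2\tau\arcsin\frac{\tau\omega_h}{2},\qquad \nu=\omega_h\Big(1-\frac{\tau^2\omega_h^2}{4}\Big)^{1/2}.
\end{equation}
Outside $\B_h$ we put $\eps=\omega$. For a mode of frequency $\omega_h$, the linear Verlet step acts on position and momentum by the matrix
\[
\begin{bmatrix}\cos\tau\eps&\nu^{-1}\sin\tau\eps\\-\nu\sin\tau\eps&\cos\tau\eps\end{bmatrix}.
\]
It therefore preserves the modified norm $(\nu^2|\phi|^2+|\pi|^2)^{1/2}$, which is uniformly equivalent to the energy norm; see \cite{HLW} and \cite[Section 4.1]{BLM}. We use this norm to define the annihilation operators of the grid. Then the Hilbert space of the grid is the subspace $\F_h\subset\F$ of vectors with no particles outside $\B_h$, and up to a phase
\begin{equation}\label{split}
U_h=e^{-i\tau V_h/2}e^{-i\tau H_0}e^{-i\tau V_h/2}.
\end{equation}
Here $V_h$ is given by \eqref{fields} with $\B=\B_h$ and with $h^2\sum_x$ in place of the integral, so momentum is conserved modulo $2\pi/h$. The bare mass is $m_h^2=m^2+2\sigma-12\lambda\sum_kg(k)$. For $\kappa<1/2$ we choose
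\begin{equation}\label{sigmah}
\sigma=96\lambda^2\sum_{q_1+q_2+q_3\equiv0}g(q_1)g(q_2)g(q_3)\,\frac\tau2\cot\frac{\tau E}{2}.
\end{equation}
We also use the Hamiltonians $H_\Lambda^h$ defined by \eqref{fields}, \eqref{sigma} and \eqref{latt} with $\B=\{|k|\le\Lambda\}$ and $\Lambda\ll1/h$.

Constants may depend on $m$, $\lambda$ and $\kappa$. The functions \eqref{latt} are uniformly Lipschitz and comparable to $\jk k$ on $\B_h$. They satisfy
\begin{equation}\label{disp}
|\eps-\omega|+|\nu-\omega|\lesssim h^2\jk k^3,\qquad \tau\eps(k)=\Theta(hk)+O(h),
\end{equation}
where $\Theta(\theta)=2\arcsin\big(\kappa(\sin^2(\theta_1/2)+\sin^2(\theta_2/2))^{1/2}\big)$. Note that $4\max\Theta<2\pi$ exactly when $\kappa<1/2$.

Let $K$ be the largest cutoff present, with $K=1/h$ for the circuit. We write $X\prec Y$ if $X\le C_\eta K^\eta Y$ for every $\eta>0$. We often use
\begin{equation}\label{conv}
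g\lesssim1,\qquad \sum_kg(k)^2\lesssim\log K,\qquad g^{*j}\lesssim K^{j-2}\log K\quad(j\ge2).
\end{equation}
The power $g^{*0}$ is the unit mass at $0$. The counterterms \eqref{sigma} and \eqref{sigmah} are bounded by a power of $\log K$.

\section{Stability of the cutoff Hamiltonians}\label{sec:apriori}
Let $P_\Lambda$ be the spectral projection of $H_\Lambda-E_\Lambda$ onto $[0,\log\Lambda]$. We show that its range contains few particles. This range has no particles above $\Lambda$, so in this section we discard those modes and put $K=\Lambda$. We adapt the variational method of Barashkov and Gubinelli \cite{BG}. Since we allow losses of $\Lambda^\eta$, no cancellation of logarithmic divergences is needed.

Let $\beta\in\{2,4\}$. Let $(W_s)_{0\le s\le1}$ be a Brownian motion such that $W=W_1$ is the centred Gaussian field on $(\mathbb R/\beta\mathbb Z)\times\T$ with covariance $G=(-\partial_t^2+\omega^2)^{-1}1_{|k|\le\Lambda}$. Its Cameron--Martin norm is $\|v\|^2=\int|\partial_tv|^2+|\omega v|^2$. By the Feynman--Kac formula,
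\[
\operatorname{Tr}e^{-\beta H_\Lambda}=Z_\beta\,\E e^{-A(W)},\qquad A(\phi)=\iint\mathsf v(\phi),\qquad \mathsf v(\phi)=\lambda\wick{\phi^4}+\sigma'\wick{\phi^2}+c'.
\]
Here $Z_\beta\asymp1$, Wick powers now refer to $G$, and $|\sigma'|+|c'|\prec1$.

Hats denote spatial Fourier coefficients at a fixed time. The spaces $H^s$, $B^s_{1,\infty}$ and $\CC^s=B^s_{\infty,\infty}$ are taken over $\T$. With $u_k(t)=\sinh(\omega(k)(1-t))/\sinh\omega(k)\le e^{-\omega(k)t}$, define
\[
[F]_r^2=\sum_{k_1,\dots,k_r}\prod_ig(k_i)\,\Big|\int_0^1\prod_iu_{k_i}(t)\,\hat F(t,k_1+\dots+k_r)\,dt\Big|^2 .
\]
Cauchy--Schwarz in $t$ gives a factor $1/E$, and \eqref{conv} then yields
\begin{equation}\label{semi}
[F]_r\prec\|F\|_{L^2H^{(r-3)/2}},\qquad r=1,2,3.
\end{equation}

\begin{lemma}\label{lem:stoch}
Let $Y=4\lambda\int_0^1G*\wick{W_s^3}\,ds$. Then $|\E\iint\wick{W^2}Y^2|\prec1$, and every moment of
\[
\ZZ=1+\sup_t\big(\|W\|_{\CC^{-1/2}}+\|\wick{W^2}\|_{\CC^{-1}}+\|Y\|_{\CC^{1/2}}\big)+\|\wick{W^2}Y\|_{L^2H^{-1}}+\sum_{r=1}^4[\wick{W^{4-r}}]_r
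\]
is $\prec1$.
\end{lemma}
\begin{proof}
The space-time Fourier coefficients of $G$, $G^2$ and $G^3$ at $(k_0,k)$ are non-negative. They are $\lesssim\jk{(k_0,k)}^{-2}$, $\lesssim\jk{(k_0,k)}^{-1}$ and $\prec1$, respectively. Put $\Psi_c=G^{1+c}*G^{3-c}*G^{1+c}$ for $c=0,1,2$. Summing over $k_0$ gives $|\hat\Psi_c(t,k)|\prec\jk k^{c-3}$. Also $\widehat{G^j}(t,k)\lesssim g^{*j}(k)$. Hence
\[
\E|\hat W|^2\lesssim g,\qquad \E|\widehat{\wick{W^2}}|^2\prec1,\qquad \E|\hat Y|^2\prec\jk k^{-3}.
\]
Expand $\wick{W^2}Y$ in Wiener chaoses according to the number $c$ of contractions, and bound each symmetrized kernel by the unsymmetrized one. This gives
\[
\E|\widehat{\wick{W^2}Y}|^2\lesssim\sum_{c=0}^2g^{*(2-c)}*\hat\Psi_c(0,\cdot)\prec1.
\]
Wick's theorem gives $|\E\iint\wick{W^2}Y^2|\lesssim\Psi_1(0)\prec1$.

The bound for $G^3$ gives $\E[\wick{W^3}]_1^2\prec\sum_kg(k)\|u_k\|_{L^2}^2\prec1$. For $r\ge2$ we use $\int_0^1\prod_iu_{k_i}\lesssim(g(k_1)g(k_2))^{1/2}$ and obtain
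\[
\E[\wick{W^{4-r}}]_r^2\lesssim\Big(\sum_kg(k)^2\Big)^2\sup g*g\prec1.
\]
Gaussian hypercontractivity and Bernstein's inequality turn these second moments into the asserted bounds at each fixed $t$. The H\"older norms in $t$ have moments that are polynomial in $\Lambda$. So the supremum can be restricted to polynomially many times, which costs a factor $\Lambda^\eta$.
\end{proof}

We define
\[
Q(\phi)=\sum_{r=1}^4[\mathsf v^{(r)}(\phi)]_r+\|e^{-\omega/2}\phi(0)\|_{L^2}+\|e^{-\omega/2}\phi(1)\|_{L^2}.
\]

\begin{lemma}\label{lem:var}
There are numbers $e_2,e_4$ with $|e_4-e_2|\prec1$ such that, for every $\eta>0$,
\[
\beta e_\beta-C_\eta\Lambda^\eta\le\log\E e^{-A}\le\log\E e^{-A+Q^{1/3}}\le\beta e_\beta+C_\eta\Lambda^\eta .
\]
\end{lemma}
\begin{proof}
We use the Bou\'e--Dupuis formula \cite{BD} in the form \cite[Theorem 7]{Us}. If $F(W)$ and $e^{-F(W)}$ are square integrable, then
\[
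-\log\E e^{-F(W)}=\inf_b\E\Big[F(W+X)+\frac12\int_0^1\|b_s\|^2ds\Big],\qquad X=\int_0^1b_s\,ds,
\]
where $b$ runs over progressively measurable drifts. It applies to $F=A$ and $F=A-Q^{1/3}$, since for fixed $\Lambda$ both are bounded below by $-C(1+\sup|\phi|)$. For the same reason we may assume that $b$ has finite expected energy.

Write $b_s=v_s-4\lambda G*\wick{W_s^3}$, so that $X=v-Y$ with $v=\int_0^1v_s\,ds$. Since $\wick{W_s^3}$ is a martingale,
\[
\E\Big[4\lambda\iint\wick{W^3}X+\frac12\int_0^1\|b_s\|^2ds\Big]=-\beta e_\beta+\frac12\E\int_0^1\|v_s\|^2ds,\qquad e_\beta=12\lambda^2\iint G^4,
\]
and $\int_0^1\|v_s\|^2ds\ge\|v\|^2$. For $|t|\le\beta/2$ we have $\hat G(t,k)=g(k)e^{-\omega|t|}+O(e^{-\omega})$. The bound for $G^3$ therefore gives $|e_4-e_2|\prec1$.

Apart from $c'$ and terms of mean zero, the rest of $A(W+X)$ is
\begin{equation}\label{rest}
\iint\lambda\big(6\wick{W^2}X^2+4WX^3+X^4\big)+\sigma'(2WX+X^2).
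\end{equation}
All spatial frequencies are $\lesssim\Lambda$. The paraproduct estimates \cite[Chapter 2]{BCD}, summed over logarithmically many blocks, give for $s>0$
\begin{gather*}
\|Fw\|_{H^{-s}}\prec\|F\|_{\CC^{-s}}\|w\|_{H^s},\qquad \|Fw\|_{\CC^{-s}}\prec\|F\|_{\CC^{-s}}\|w\|_{\CC^s},\\
\Big|\int Fw\Big|\prec\|F\|_{\CC^{-s}}\|w\|_{B^s_{1,\infty}}.
\end{gather*}
In particular $\|WY^j\|_{\CC^{-1/2}}\prec\ZZ^{j+1}$. At a fixed time,
\[
\|v^2\|_{B^1_{1,\infty}}\lesssim\|v\|_{L^2}\|v\|_{H^1},\qquad \|v^3\|_{B^{1/2}_{1,\infty}}\lesssim\|v\|_{L^4}^{5/2}\|v\|_{H^1}^{1/2}.
\]
Insert $X=v-Y$ in \eqref{rest}. We have $X^4\ge v^4/8-Y^4$, and Lemma \ref{lem:stoch} bounds the mean of $\wick{W^2}Y^2$. With $\ell=1+\|v\|_{L^4_{t,x}}$, the other terms are
\[
\prec\ZZ^4\big(\ell^2+\ell(1+\|v\|)+\ell^{5/2}(1+\|v\|)^{1/2}\big).
\]
By Young's inequality this is at most $\frac\lambda{16}\|v\|_{L^4_{t,x}}^4+\frac18\|v\|^2+C_\eta\Lambda^\eta\ZZ^C$. The choice $v=0$ now proves the lower bound of the lemma.

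For the upper bound it remains to show that $Q(W+X)\prec\ZZ^3(1+\|v\|)^3$, because then $Q^{1/3}$ is absorbed in the same way. The pure Wick powers of $W$ are part of $\ZZ$. For the other terms we use \eqref{semi}, which requires bounds for
\begin{gather*}
3\wick{W^2}X+3WX^2+X^3\ \text{ and }\ W+X\quad\text{in }L^2H^{-1},\\
2WX+X^2\quad\text{in }L^2H^{-1/2},\qquad X\quad\text{in }L^2L^2 .
\end{gather*}
They follow from Lemma \ref{lem:stoch}, the product estimates and
\[
\|v\|_{L^6_{t,x}}+\|v\|_{L^\infty H^{1/2}}\lesssim\|v\|,\qquad \|v^2\|_{H^{1/2}}\prec\|v\|_{H^1}\|v\|_{H^{1/2}}.
\]
The two trace terms in $Q$ are $\lesssim\ZZ+\|v\|$.
\end{proof}

\begin{prop}\label{prop:number}
For every $p$ we have $\|(N+1)^pP_\Lambda\|\prec1$.
\end{prop}
\begin{proof}
Realize $\F$ as $L^2$ of the Gaussian measure with covariance $g$. Let $D$ be the gradient in its standard Gaussian coordinates $x$. Then
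\[
\|D^j\psi\|^2=\langle\psi,N(N-1)\cdots(N-j+1)\psi\rangle.
\]
The kernel of $e^{-H_\Lambda}$ is the expectation of $e^{-F}$ over the Ornstein--Uhlenbeck bridge $\phi$ from $x$ to $x'$ on $[0,1]$. By Mehler's formula,
\[
F=\int_0^1\!\!\int\mathsf v(\phi)-\sum_k\frac{2e^{-\omega}x_kx_k'-e^{-2\omega}(x_k^2+x_k'^2)}{2(1-e^{-2\omega})}+\mathrm{const}.
\]
A change of $x_k$ changes the bridge by $g(k)^{1/2}u_k(t)$ times the corresponding normalized mode. Hence $\sum_{r\ge1}|D^rF|\lesssim1+Q(\phi)$, where $|\cdot|$ is the Hilbert--Schmidt norm. Fa\`a di Bruno's formula gives $|D^je^{-F}|\le(Cj)^j(1+Q)^je^{-F}$.

Two bridges with the same endpoints form the periodic field with $\beta=2$. By Cauchy--Schwarz and reflection symmetry,
\[
\|D^je^{-H_\Lambda}\|_{\rm HS}^2\le Z_2(Cj)^{2j}\,\E\big[e^{-A}(1+Q)^{2j}\big]\le(Cj)^{8j}\,\E e^{-A+Q^{1/3}}.
\]
Lemma \ref{lem:var} also gives
\[
e^{2E_\Lambda}\le\operatorname{Tr}e^{-2H_\Lambda}/\operatorname{Tr}e^{-4H_\Lambda}\le\exp(-2e_2+C_\eta\Lambda^\eta).
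\]
A unit vector $\psi=P_\Lambda\psi$ equals $e^{-H_\Lambda}\psi'$ with $\|\psi'\|\le\Lambda e^{E_\Lambda}$. Therefore $\|D^j\psi\|^2\le(Cj)^{8j}\exp(C_\eta\Lambda^\eta)$. For $j=\lceil\Lambda^\eta\rceil$ we obtain $\langle\psi,N^j\psi\rangle^{1/j}\le C_\eta j^8$. H\"older's inequality completes the proof.
\end{proof}

\section{The dressing transformation}\label{sec:dress}
Let $\delta>0$ be small, $K$ large and $R=K^\delta$. We write $X\lss Y$ if $X\le CR^{C'}Y$ with an exponent $C'$ that does not depend on $\delta$. Only finitely many such exponents are needed, and $\delta$ is chosen after them. The idea of dressing is due to Glimm \cite{Gl}. We leave the nearly resonant terms in place, as in \cite{GW}, and let the transformation depend periodically on time, as in \cite{ADHH}.

\subsection{Wick polynomials}
A Wick polynomial with symbol $(w_r)$ is an operator
\[
\sum_r\ \sum_{k_1+\dots+k_r=0}\ \sum_{\pm}w_r(k,y)\,\wick{\phi^\pm_{k_1}\cdots\phi^\pm_{k_r}},\qquad y_i=\pm\eps(k_i).
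\]
Here $r$ runs over a fixed finite set of positive even integers, and $w_r$ is symmetric in the pairs $(k_i,y_i)$. For the circuit, momenta are added modulo $2\pi/h$. The commutator with $H_0$ multiplies the symbol by $\Delta=y_1+\dots+y_r$.

Let $\PP_n$ be the class of Wick polynomials whose symbols are smooth in $y\in\mathbb R^r$ and satisfy
\[
|\partial_y^\alpha w_r|\lss K^{2-n-r/2-|\alpha|}\qquad\text{for all }\alpha.
\]
The quartic part of $V$ belongs to $K\PP_1$, and its mass term belongs to $K\PP_2$.

\begin{lemma}\label{lem:wick}
\begin{enumerate}[i.]
\item The commutator of elements of $\PP_n$ and $\PP_{n'}$ belongs to $\PP_{n+n'}$, up to a constant.
\item Let $A$ be the part of an element of $\PP_n$ with $r_+$ creation and $r_-$ annihilation operators, and let $r=r_++r_-$. Then $\|A(N+1)^{-r/2}\|\lss K^{1-n}$. If $r\ge4$ and $r_+r_->0$, the bound improves to $K^{1/2-n}$.
\end{enumerate}
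\end{lemma}
\begin{proof}
By Wick's theorem, the term of the commutator with $c\ge1$ contractions has as its symbol a multiple of the symmetrization of
\begin{equation}\label{contr}
\begin{split}
\sum_q\prod_{i=1}^cg(q_i)\big[&w(k,q;y,-\eps(q))\,w'(k',-q;y',\eps(q))\\
&-w(k,q;y,\eps(q))\,w'(k',-q;y',-\eps(q))\big],
\end{split}
\end{equation}
where $q_1+\dots+q_c$ is fixed. For $c\ge2$, the sum contributes a factor $\lss K^{c-2}$ by \eqref{conv}. For $c=1$, the mean value theorem gains $\eps(q)/K$ in the bracket. Since $g\eps\lesssim1$, the factor is again $\lss K^{c-2}$. The degree drops by $2c$, which proves (i).

The norm $\|A(N+1)^{-r/2}\|$ is bounded by a constant times the norm of the kernel of $A$, viewed as an operator between $\ell^2$ spaces. Decomposing according to total momentum, we bound the latter by
\begin{equation}\label{kernel}
\sup|w_r|\,\sup_k\big(g^{*r_+}(k)\,g^{*r_-}(k)\big)^{1/2}.
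\end{equation}
Now (ii) follows from \eqref{conv}.
\end{proof}

Let $\Pi$ be the projection onto $N\le K^{1/12}$.

\begin{lemma}\label{lem:growth}
Let $S=B^*-B+S'$ be a skew-symmetric Wick polynomial of degree at most six. Suppose that $B^*$ has four creation operators, no annihilation operator and a symbol $\lss1/K$. Suppose also that $\|S'(N+1)^{-3}\|\lesssim K^{-1/4}$, and put $b=\|B^*\Omega\|$. Then
\begin{equation}\label{boson}
\|B\psi\|+\|B^*\psi\|\lesssim(1+b)\|(N+1)^{1/2}\psi\|\qquad\text{for }\psi=\Pi\psi.
\end{equation}
Moreover, for $L\ge(1+b)^2$ and $|u|\le1$,
\begin{equation}\label{growth}
\|(N+L)^pe^{u\Pi S\Pi}(N+L)^{-p}\|\le\exp\big(C_p(1+b)L^{-1/2}\big).
\end{equation}
\end{lemma}
\begin{proof}
The operator $[B,B^*]-b^2$ consists of the terms with one, two or three contractions. Their kernels are products of two kernels of norm $\lss K^{-1/2}$, by \eqref{kernel}. So this operator has norm at most $1$ on the range of $\Pi$. If $b_n$ is the norm of $B^*$ on the $n$-particle space, we obtain $b_n^2\le b_{n-4}^2+b^2+1$, where $b_n=0$ for $n<0$. This proves \eqref{boson}.

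Since $\|\Pi S'\Pi\|\lesssim1$, the operator $\Pi S\Pi$ is banded with respect to $N$, with blocks of norm $\lesssim(1+b)(n+1)^{1/2}$. Conjugation by $(N+L)^p$ multiplies these blocks by $1+O(1/(n+L))$. It therefore changes the skew-symmetric generator by an operator of norm at most $C_p(1+b)L^{-1/2}$, and \eqref{growth} follows.
\end{proof}

\subsection{Removal of the highest frequencies}
We treat two cases together. In each there are two real functions $\dot t(s)$ and $\mu(s)$ of period $s_*$, both with integral $\tau$ over one period, and $t(s)=\int_0^s\dot t$.
\begin{itemize}
\item[(H)] We compare $H_K$ with $H_\Lambda$, or $H_K^h$ with $H^h_\Lambda$ when $K\le h^{\delta-1}$. Here $K/R\le\Lambda\le K$ and $\dot t=\mu=1$. In this case we give $\tau$ and $s_*$ the auxiliary value $1/(20K)$, without changing $\eps$ and $\nu$.
\item[(C)] We compare the circuit with $H^h_\Lambda$, where $\kappa<1/2$, $K=1/h$ and $\Lambda=K/R$. Here $V_K=V_h$, $s_*=2\tau$, $\dot t=1_{[\tau/2,3\tau/2]}$ and $\mu=1-\dot t$ on $[0,s_*]$.
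\end{itemize}
The two generators are
\[
\GG_K=-i(\dot tH_0+\mu V_K),\qquad \GG_\Lambda=-i\dot t(H_0+V_\Lambda).
\]
In case (C), the propagator of $\GG_K$ over one period is \eqref{split}. We call a tuple of momenta \emph{low} if all of them satisfy $|k_i|\le\Lambda$, and \emph{high} otherwise.

\begin{prop}\label{prop:step}
For $\delta$ small enough there are $c,p>0$, a continuous, piecewise $C^1$ and $s_*$-periodic family of unitaries $T(s)$, and a real periodic function $\gamma(s)$, such that
\begin{equation}\label{defect}
\big\|(T^{-1}\GG_KT-T^{-1}\dot T-\GG_\Lambda-i\gamma)\psi\big\|\lesssim K^{-c}\|(N+1)^p\psi\|.
\end{equation}
In case (H) this holds for all $\psi$ in the domain of $H_0$ and $N^p$, and $T$ and $\gamma$ are constant. In case (C) it holds for those without particles above $\Lambda$.

Moreover, $T$ commutes with the number operators of the modes outside the upper cutoff. For every $p'$, and uniformly for bounded $f$ with a fixed support,
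\begin{equation}\label{Tprop}
\|(N+1)^{p'}T^{\pm1}(N+1)^{-p'}\|\le C_{p'}(\log K)^{3p'},\qquad \|[T,\WW(f)](N+1)^{-p}\|\lesssim K^{-c}.
\end{equation}
\end{prop}
\begin{proof}
We take $T=e^{\hat S}$ with $\hat S=\Pi S\Pi$ and $S=S_1+S_2$. The $S_n(s)\in\PP_n$ will be skew-symmetric, and $S_1$ will be quartic. Put $D_n=\dot S_n+i\dot t[H_0,S_n]$.

\emph{Step 1: the homological equation.} Let $w(s)$ be a periodic symbol. The periodic solution of $\dot z+i\dot t\Delta z=w$ is
\[
\Gamma w(s)=e^{-i\Delta t(s)}\Big(\int_0^se^{i\Delta t}w\,ds'+\frac1{e^{i\tau\Delta}-1}\int_0^{s_*}e^{i\Delta t}w\,ds'\Big).
\]
Fix a smooth even function $\chi$ with values in $[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Define
\[
\chi^0_\rho=\chi(\tau\Delta/\rho),\qquad \chi^1_\rho=\sum_{j\ne0}\chi((\tau\Delta-2\pi j)/\rho),\qquad \chi_\rho=\chi_\rho^0+\chi_\rho^1,
\]
where $\rho$ is a fixed negative power of $R$. If $w\in K\PP_n$, then $\Gamma((1-\chi_\rho)w)\in\PP_n$. If in addition $w$ is independent of $y$ and has mean zero in $s$, the pole at $\Delta=0$ cancels, and $\Gamma((1-\chi_\rho^1)w)\in\PP_n$. These operations preserve skew-symmetry. In case (H) they map constant symbols to constant symbols.

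At the physical values of $y$, the function $\chi^1_\rho$ vanishes for degrees up to six in case (H). In case (C) it vanishes for degrees up to four, because $\kappa<1/2$.

Write $-i\mu V_K=X_1+X_2$ and $-i\dot tV_\Lambda=X_1'+X_2'$, where the first terms are quartic and the second ones quadratic. The symbol of $X_1-X_1'$ is $-i\lambda(\mu1_{\rm high}+(\mu-\dot t)1_{\rm low})$. With $\rho=R^{-2}$ we choose $D_1$ to have the symbol
\[
-i\lambda\big(\mu1_{\rm high}(1-\chi_\rho)+(\mu-\dot t)1_{\rm low}(1-\chi^1_\rho)\big),
\]
and we put $S_1=\Gamma D_1$.

On the terms with four creation operators, the symbol of $S_1$ is $\lesssim1/E\lesssim(g(k_1)g(k_2))^{1/2}$. By \eqref{conv}, Lemma \ref{lem:growth} therefore applies to $S$ with $b^2\lesssim\log^3K$, for any $S_2\in\PP_2$. This gives the first bound in \eqref{Tprop}.

\emph{Step 2: expansion.} Call an operator $A$ \emph{negligible} if $\|A(N+1)^{-p}\|\lesssim K^{-1/4}$ for some $p$. With $D=D_1+D_2$ we have the identity
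\[
T^{-1}\GG_KT-T^{-1}\dot T-\GG_\Lambda=T^{-1}(X_1+X_2)T-X_1'-X_2'-\int_0^1e^{-u\hat S}\Pi D\Pi e^{u\hat S}du.
\]
By \eqref{growth}, the part of $e^{u\hat S}(N+1)^{-p}$ with $N>K^{1/12}/2$ has norm $\prec K^{-p/12}$. Wick polynomials are bounded by powers of $K$ and $N$. So, at a negligible cost, we may drop $\Pi$ from $\Pi D\Pi$ and from commutators with $\hat S$.

Now expand the conjugations by Taylor's formula with a remainder of second order. By Lemma \ref{lem:wick}, all double commutators, and all commutators that contain $X_2$, $D_2$ or $S_2$, belong to $K\PP_3$ up to constants. Such operators are $\lss K^{-1}$ relative to a power of $N+1$. Up to an imaginary constant $i\gamma$ and negligible terms, the right-hand side is therefore
\begin{equation}\label{two}
(X_1-X_1'-D_1)+(\Xi-D_2),\qquad \Xi=X_2-X_2'+[X_1-\tfrac12D_1,S_1].
\end{equation}
We omit the constant term of $\Xi$, so that $\Xi\in K\PP_2$. It has degree at most six.

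The commutator of $S$ with a fixed $a_k$ or $a_k^*$ is also negligible. For $S_1$, the analogue of \eqref{kernel} with one leg fixed is $\lss K^{-1/2}$. For $S_2$ we use Lemma \ref{lem:wick}. Duhamel's formula, applied to $T$ and then to $\WW(f)$, gives the second bound in \eqref{Tprop}.

\emph{Step 3: the resonant terms of first order.} The first bracket in \eqref{two} has the symbol $-i\lambda\mu1_{\rm high}\chi^0_\rho$. On its support $\ell=\max|k_i|>\Lambda$ and $|\Delta|\lesssim\Lambda/R$. In case (C) the annihilated momenta are at most $\Lambda$. Hence $\ell\lesssim\Lambda$ in that case, and momentum is conserved exactly.

In both cases \eqref{disp} gives $|\eps(k_i)-|k_i||\lesssim\ell/R$. So the sums of $|k_i|$ over the created and over the annihilated particles are both comparable to $\ell$, and they differ by $O(\ell/R)$.

For any $k$ and any $M\ge R$ we claim that
\begin{equation}\label{shell}
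\sum_{q:\ |q|+|k-q|=M(1+O(1/R))}g(q)g(k-q)\lesssim R^{-1/2}.
\end{equation}
Compare the sum with $\int dx/(|x||k-x|)$ over a slightly wider shell. In elliptic coordinates this integral is $2\pi\int(M'^2-|k|^2)^{-1/2}dM'$. It is taken over the $M'>|k|$ with $M'=M(1+O(1/R))$, which proves \eqref{shell}.

With two particles on each side, \eqref{shell} and Schur's test bound the kernel by $CR^{-1/2}$. With a single particle $k$ on one side, the squared norm of the kernel is at most $C\sup_kg(k)\sum g(q_1)g(q_2)g(q_3)$, summed over the resonant triples. Let $q_3$ be the smallest momentum and apply \eqref{shell} to $q_1,q_2$. Since $g(k)\sum_{|q_3|\lesssim|k|}g(q_3)\lesssim1$, the result is $\lesssim R^{-1/2}$. The first bracket in \eqref{two} thus contributes at most $CR^{-1/4}\|(N+1)^2\psi\|$.

\emph{Step 4: the mass term.} Let $\zeta(s;k,y)$ be the symbol of the quadratic part of $\Xi$ at momenta $(k,-k)$, and let $\zeta_0(s)=\zeta(s;0,0)$. We claim that
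\begin{equation}\label{mass}
|\zeta(s;k,y)-\zeta_0(s)|\lss\frac{|k|+|y|}{K},\qquad \int_0^{s_*}\zeta_0\,ds=0.
\end{equation}
The dependence on $y$ is controlled by $\Xi\in K\PP_2$, and the estimate is trivial for $|k|>\Lambda/2$. For smaller $k$ we have to consider \eqref{contr} with $c=3$. Its bracket depends on $q$ only through $1_{\rm low}$ and $E$. It is $\lss K^{-1}$, and its derivative in $E$ is $\lss K^{-2}$.

Shift $q_3$ by $k$. This changes $E$ by $O(|k|)$. Also $\sum_q|g(q-k)-g(q)|\lesssim|k|\log K$, and the same holds for $g1_{|q|\le\Lambda}$. Together with \eqref{conv}, this proves the first part of \eqref{mass}.

For the second part, fix a triple $q$ with sum zero and energy $E$. Put $d=\mu$ if it is high and $d=\mu-\dot t$ if it is low. The cutoffs in $D_1$ vanish at $\Delta=\pm E$. So the symbol of $S_1$ is $-i\lambda z$ at $\Delta=E$ and $-i\lambda\bar z$ at $\Delta=-E$, where $z$ is the periodic solution of $\dot z+i\dot tEz=d$. There are $96$ triple contractions, and \eqref{contr} gives
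\[
\zeta_0=-i\Big(\mu\sigma_K-\dot t\sigma_\Lambda+96\lambda^2\sum_qg(q_1)g(q_2)g(q_3)\,(2\mu-d)\operatorname{Im}z\Big).
\]
Here $\sigma_K$ and $\sigma_\Lambda$ are the counterterms of $V_K$ and $V_\Lambda$.

Let $z_1$ be the periodic solution with source $\mu$. The one with source $\dot t$ is $z_2=1/(iE)$. Integrating the equation for $z_1$ over a period gives $\int\dot tz_1=\tau/(iE)=\int\mu z_2$. Hence
\[
\int_0^{s_*}(2\mu-d)\operatorname{Im}z\,ds=\int_0^{s_*}\mu\operatorname{Im}z_1\,ds+\frac\tau E1_{\rm low}.
\]
In case (H) we have $\operatorname{Im}z_1=-1/E$. In case (C) the value of $z_1$ just before a kick is $\tau/(e^{i\tau E}-1)$. Its imaginary part $-\frac\tau2\cot\frac{\tau E}2$ is constant during the kick. So \eqref{sigma} and \eqref{sigmah} give $\int\zeta_0=0$.

\emph{Step 5: the terms of second order.} Write $\Xi=\zeta_0\int\wick{\phi^2}+\Xi'$. Let $\rho'=R^{-p_0}$, with $p_0$ to be chosen, and put
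\[
D_2=(1-\chi^1_{\rho'})\,\zeta_0\int\wick{\phi^2}+(1-\chi_{\rho'})\,\Xi',\qquad S_2=\Gamma D_2 .
\]
By Step 1 and \eqref{mass}, $S_2\in\PP_2$. The second bracket in \eqref{two} equals $\chi_{\rho'}\Xi'$. The exponents of $R$ in the bounds for $\Xi'$ do not depend on $p_0$.

The terms of $\chi_{\rho'}\Xi'$ with both creation and annihilation operators are negligible. This follows from Lemma \ref{lem:wick} in degrees four and six, and from \eqref{mass} in degree two. For the other terms we estimate the $\ell^2$ norm of the kernel. On the support of $\chi^0_{\rho'}$ all momenta are $\lesssim\rho'K$. By \eqref{conv}, and by \eqref{mass} in degree two, the squared norm is $\lss\rho'^2$.

There remains the term of degree six in case (C), with $|\tau E-2\pi|\le\rho'$. No other multiple of $2\pi$ occurs, since $6\max\Theta<3\pi$. Its squared norm is $\lss K^{-4}\sum\prod_ig(k_i)$, summed over the resonant tuples.

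Consider $F_6=\sum_{i=1}^6\Theta(\theta_i)$ on the torus $\sum_i\theta_i\equiv0$. It is Lipschitz and subanalytic, and off a set of codimension two it is analytic and non-constant. So its level sets are subanalytic and nowhere dense. By {\L}ojasiewicz's inequality \cite{BM}, $|F_6-2\pi|$ dominates a power of the distance to $\{F_6=2\pi\}$, if that set is non-empty. Hence $\{|F_6-2\pi|\le2\rho'\}$ has measure $\lesssim\rho'^{7c_1}$ for some $c_1=c_1(\kappa)\in(0,1)$. By \eqref{disp}, the number of resonant tuples is $\lesssim\rho'^{7c_1}K^{10}$.

Those with all $|k_i|\ge\rho'^{c_1}K$ contribute $\lesssim\rho'^{c_1}K^4$ to the sum. The others contribute $\lesssim\rho'^{c_1}K^4\log K$ by \eqref{conv}. We now choose $p_0$, independently of $\delta$, so that all these norms are $\lesssim1/R$. Finally we choose $\delta$. This proves \eqref{defect} with $c=\delta/4$.
\end{proof}

\section{Strong convergence analysis}\label{sec:conv}

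\subsection{Convergence of the cutoff Hamiltonians}
\begin{theorem}\label{thm:ham}
There are unitaries $\TT_\Lambda$ on $\F$, a self-adjoint operator $H\ge0$ with compact resolvent, and unitaries $\WW_\infty(f)$ satisfying the Weyl relations, such that as $\Lambda\to\infty$:
\begin{enumerate}[i.]
\item $\TT_\Lambda^{-1}(H_\Lambda-E_\Lambda)\TT_\Lambda\to H$ in the norm resolvent sense;
\item $\TT_\Lambda^{-1}\WW(f)\TT_\Lambda\to\WW_\infty(f)$ strongly;
\item $\|(N+1)^p\TT_\Lambda\psi\|\prec1$ for all $\psi\in\mathcal D$ and all $p$.
\end{enumerate}
\end{theorem}
\begin{proof}
Consider one step of type (H), from $\Lambda$ to $K$, with $\eps=\omega$. Take the expectation of the operator in \eqref{defect} in a ground state of $H_\Lambda$, and then in a ground state of $T^{-1}H_KT$. By Proposition \ref{prop:number} and \eqref{Tprop}, both vectors have moments of $N$ that are $\prec1$. The variational principle gives $|E_K-E_\Lambda+\gamma|\prec K^{-c}$. Hence $H'=T^{-1}(H_K-E_K)T$ and $H''=H_\Lambda-E_\Lambda$ satisfy
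\begin{equation}\label{onestep}
\|(H'-H'')\psi\|\prec K^{-c}\|(N+1)^p\psi\|.
\end{equation}
Let $\mathcal R=(H'+1)^{-1}-(H''+1)^{-1}$ and $P'=T^{-1}P_KT$. The resolvent identity and Proposition \ref{prop:number} give $\|\mathcal RP_\Lambda\|+\|P'\mathcal R\|\prec K^{-c}$. Also $\|(1-P')\mathcal R(1-P_\Lambda)\|\le2/\log\Lambda$. Therefore $\|\mathcal R\|\lesssim1/\log\Lambda$.

Fix a large $\Lambda_0$ and put $\Lambda_{j+1}=\Lambda_j^{1/(1-\delta)}$ and $\TT_{\Lambda_0}=1$. For $\Lambda_j<\Lambda\le\Lambda_{j+1}$ put $\TT_\Lambda=T\TT_{\Lambda_j}$, where $T$ belongs to the step from $\Lambda_j$ to $\Lambda$. There are $O(\log\log\Lambda)$ steps in total, so \eqref{Tprop} proves (iii).

Let $\tilde H_\Lambda=\TT_\Lambda^{-1}(H_\Lambda-E_\Lambda)\TT_\Lambda$. Since $\sum_j1/\log\Lambda_j<\infty$, the operators $(\tilde H_\Lambda+1)^{-1}$ converge in norm to a compact operator $\mathcal R_\infty$ with $0\le\mathcal R_\infty\le1$. For $\psi\in\mathcal D$, the vectors $(\tilde H_\Lambda+1)\psi$ converge by \eqref{onestep} and (iii), and $\mathcal R_\infty$ maps their limit to $\psi$. So $\mathcal R_\infty$ has dense range, and $H=\mathcal R_\infty^{-1}-1$ satisfies (i).

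By (iii) and \eqref{Tprop}, the operators in (ii) and their adjoints converge on $\mathcal D$. This proves (ii), and the Weyl relations pass to the limit.
\end{proof}

\begin{rem}
At weak coupling the interaction is visible in the spectrum of $H$. Let $m\le\pi$ and $\lambda\le1$. In Section \ref{sec:apriori}, every term absorbed by the quartic term carries a factor $\lambda$, so Proposition \ref{prop:number} is uniform in $\lambda$. Every error term in \eqref{defect} also carries a factor $\lambda$. By \eqref{onestep} and the min-max principle, the first three eigenvalues $0\le\mathcal E_1\le\mathcal E_2$ of $H$ then differ from those of $H_{\Lambda_0}-E_{\Lambda_0}$ by $O(\lambda\Lambda_0^{-c/2})$. First-order perturbation theory at fixed $\Lambda_0$ gives
\[
\mathcal E_2-2\mathcal E_1=3\lambda/m^2+O(\lambda\Lambda_0^{-c/2})+O_{\Lambda_0}(\lambda^2).
\]
This is positive for large $\Lambda_0$ and small $\lambda$, whereas a free Bose field has $\mathcal E_2\le2\mathcal E_1$.
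\end{rem}

\subsection{Convergence of the circuit}
\begin{theorem}\label{thm:main}
Let $m,\lambda>0$ and $0<\kappa<1/2$, and let the bare mass be determined by \eqref{sigmah}. Let $H$ and $\WW_\infty$ be as in Theorem \ref{thm:ham}. There are contractions $J_h:\F\to\F_h$ with $J_h^*J_h\to1$ strongly, and real numbers $\gamma_h$, with the following property. For all $\psi\in\F$, $t_*>0$, $\eta>0$ and $f$, as $h\to0$,
\begin{gather}
\sup_{0\le n\tau\le t_*}\big\|e^{-in\gamma_h}U_h^nJ_h\psi-J_he^{-in\tau H}\psi\big\|\to0,\label{dyn}\\
\|\WW(f)J_h\psi-J_h\WW_\infty(f)\psi\|\to0,\label{obs}\\
\|1_{N>h^{-\eta}}J_h\psi\|\to0.\label{few}
\end{gather}
\end{theorem}
\begin{proof}
Let $\Lambda=h^{-1/2}$ and $\psi_h(t)=e^{-it(H_\Lambda-E_\Lambda)}P_\Lambda\TT_\Lambda\psi$. By Theorem \ref{thm:ham},
\begin{equation}\label{start}
\sup_{0\le t\le t_*}\|\psi_h(t)-\TT_\Lambda e^{-itH}\psi\|\to0.
\end{equation}
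The vector $\psi_h(t)$ has no particles above $\Lambda$. By Proposition \ref{prop:number}, its moments of $N$ are $\prec1$ uniformly in $t$. From \eqref{disp} and \eqref{kernel} we obtain
\[
\|(H^h_\Lambda-H_\Lambda)\psi_h(t)\|\prec h^2\Lambda^3=h^{1/2}.
\]

Now take $\delta=\delta(\kappa)$ as in Proposition \ref{prop:step}. A bounded number of steps of type (H), with the data \eqref{latt}, leads from $\Lambda$ to $\Lambda'=h^{\delta-1}$. Let $T^\flat$ be the product of their unitaries. Then $T^\flat\psi_h(t)$ has no particles above $\Lambda'$, and its moments of $N$ are $\prec1$. By \eqref{defect}, it solves the Schr\"odinger equation for $H^h_{\Lambda'}$ plus a constant, with a defect $O(h^{c'})$ for some $c'>0$.

Let $T(s)$ belong to the step of type (C), and put $\Psi(s)=T(s)T^\flat\psi_h(t(s))$. A further application of \eqref{defect} gives
\[
\|\dot\Psi-\GG_K\Psi+i\tilde\gamma(s)\Psi\|\lesssim h^{c'},
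\]
where $\tilde\gamma$ is real, periodic and independent of $\psi$, and $c'$ may have decreased. The propagator of $\GG_K$ is unitary. Duhamel's formula on $[0,2n\tau]$ therefore yields
\begin{equation}\label{duh}
\|e^{-in\gamma_h}U_h^n\Psi(0)-T(0)T^\flat\psi_h(n\tau)\|\lesssim t_*h^{c'}
\end{equation}
for a suitable $\gamma_h$.

Let $I_h$ be the projection onto $\F_h$, and define $J_h=I_hT(0)T^\flat\TT_\Lambda$. The unitary factors commute with $I_h$, so $J_h^*J_h=I_h\to1$ strongly. Now \eqref{start} and \eqref{duh} give \eqref{dyn}. For $\psi\in\mathcal D$, the limits \eqref{obs} and \eqref{few} follow from \eqref{Tprop} and Theorem \ref{thm:ham}. They extend to $\F$ by density.
\end{proof}

\begin{rem}
The convergence in \eqref{obs} is uniform for bounded $f$ with a fixed support. Since $\nu\to\omega$, it covers the exponentials of $\phi$ and $\pi$ smeared with real trigonometric polynomials. Combining \eqref{dyn} and \eqref{obs}, we see that all multi-time correlation functions of these observables in the states $J_h\psi$ converge to those of the continuum theory.
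\end{rem}

\section{Heating above the threshold}\label{sec:heat}
For $\kappa>1/2$ the circuit can create four particles from the vacuum with total energy $2\pi/\tau$. We show that the amplitudes of successive steps then add up, whatever the initial state with few particles.

\begin{theorem}\label{thm:heat}
Let $m,\lambda>0$ and $1/2<\kappa<1/\sqrt2$, and let the counterterm in $V_h$ be any real number with $|\sigma|\le h^{-1/2}$. There is $\delta>0$ such that, for $n=\lfloor h^{-\delta}\rfloor$ and the projection $\Pi_0$ onto $N\le h^{-\delta/2}$ in $\F_h$,
\[
\|\Pi_0U_h^n\Pi_0\|\lesssim h^{\delta/4}.
\]
In particular, \eqref{dyn} and \eqref{few} cannot both hold for any self-adjoint $H$ and any contractions $J_h$ with $J_h^*J_h\to1$ strongly.
\end{theorem}
\begin{proof}
Let $K=1/h$. Up to a phase,
\[
U_h^n=e^{-in\tau H_0}e^{X_n}\cdots e^{X_0},\qquad X_j=-i\tau c_je^{ij\tau H_0}V_he^{-ij\tau H_0},
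\]
where $c_0=c_n=\frac12$ and $c_j=1$ otherwise. Write $X_j=B_j^*-B_j+S_j'$, where $B_j^*$ is the part with four creation operators. By \eqref{kernel},
\[
\|B_j^*\Omega\|^2\lesssim\log K,\qquad \|S_j'(N+1)^{-2}\|\lss K^{-1/2}.
\]
Put $B=\sum_jB_j$ and $b=\|B^*\Omega\|$. Then
\[
b^2=24\lambda^2\tau^2\sum_{k_1+\dots+k_4\equiv0}\prod_ig(k_i)\,\Big|\sum_{j=0}^nc_je^{ij\tau E}\Big|^2 .
\]

The function $F_4=\sum_{i=1}^4\Theta(\theta_i)$ on the torus $\sum_i\theta_i\equiv0$ is Lipschitz. It vanishes at the origin and exceeds $2\pi$ when all $\theta_i=(\pi,\pi)$. Apply the intermediate value theorem on a tube of parallel segments joining neighbourhoods of these two points. It shows that $\{|F_4-2\pi|\le1/(2n)\}$ has measure $\gtrsim1/n$. So $\gtrsim K^6/n$ tuples satisfy $|\tau E-2\pi|\le1/n$. For these, the inner sum has modulus $\gtrsim n$. Since $g\gtrsim1/K$, we obtain
\begin{equation}\label{golden}
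b^2\gtrsim n .
\end{equation}

Let $\psi=\Pi_0\psi$ be a unit vector, and put $\Psi=e^{\Pi X_n\Pi}\cdots e^{\Pi X_0\Pi}\psi$. Apply \eqref{growth} to each factor with $L=Cn^2\log K$. All intermediate vectors then satisfy $\|(N+L)^p\cdot\|\le C_pL^p$. For small $\delta$, their parts with $N>K^{1/12}/2$ are smaller than any power of $1/K$. By Duhamel's formula, $\Psi$ differs from $e^{X_n}\cdots e^{X_0}\psi$ by $O(1/K)$.

As in the proof of Lemma \ref{lem:growth}, $[B,X_j]$ equals $\langle B^*\Omega,B_j^*\Omega\rangle$ plus an operator that is $\lss K^{-1/2}$ relative to a power of $N+1$. These constants add up to $b^2$. Commuting $B$ through the $n+1$ exponentials and using \eqref{boson}, we find
\[
\|(B-b^2)\Psi\|\le\|B\psi\|+o(1)\lesssim bK^{\delta/4}.
\]
For any unit vector $\varphi=\Pi_0\varphi$ it follows that
\[
b^2|\langle\varphi,\Psi\rangle|\le\|B^*\varphi\|+CbK^{\delta/4}\lesssim bK^{\delta/4}.
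\]
Since $H_0$ commutes with $\Pi_0$, the first assertion follows from \eqref{golden}.

Finally, $n\tau\to0$. For a unit vector $\psi$, \eqref{dyn} and \eqref{few} would therefore imply $\|\Pi_0U_h^n\Pi_0J_h\psi\|\to1$, which is a contradiction.
\end{proof}

\end{document}
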